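\documentclass[letterpaper]{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{Nm}

\title{The Non-Crossing Rule for the Anderson--Bernoulli Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, with high probability, the Anderson Hamiltonian with a Bernoulli potential on a large cube of dimension $d \ge 2$ has simple spectrum for all nonzero real coupling constants at once. Its complex level crossings form a single Galois orbit, and the monodromy group of its eigenvalues is the full symmetric group. The proof uses the recently obtained zero-free half-plane for Dedekind zeta functions.
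\end{abstract}

\maketitle

\section{Introduction}

\label{Introduction}

The \emph{non-crossing rule} of von Neumann and Wigner \cite{NW} asserts that the eigenvalues of a typical one-parameter family of real symmetric matrices never meet. It rests on a dimension count: matrices with a repeated eigenvalue form a set of codimension two. A basic family to which one would like to apply the rule is the \emph{Anderson Hamiltonian} $H(\lambda) = A + \lambda V$, where $A$ is the adjacency matrix of a cube in $\Z^d$, the potential $V$ is a diagonal matrix with independent entries, and $\lambda$ is the coupling constant; see Section \ref{Model} for definitions.

If the entries of $V$ have a continuous law, then arguments of this type are available, and they show for instance that the spectrum is almost surely simple at any given $\lambda \ne 0$ (see Lemma B.1 of \cite{AW}). If the entries are Bernoulli, there are only finitely many potentials, and a dimension count says nothing. This is harmless for $d = 1$, where the spectrum is always simple. For $d \ge 2$ repeated eigenvalues do occur, and the problem is to decide whether they are rare.

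Several works address this problem. Imbrie \cite{I} proved level spacing estimates at strong disorder, for discrete potentials that take sufficiently many values. Lindblad and Guerrero \cite{LG} asked whether the eigenvalues are simple, and the eigenvectors nowhere zero, for all but finitely many couplings. They showed that this holds almost surely for continuous laws and fails with positive probability for Bernoulli laws. The strongest earlier result that we know on the whole spectrum of the Bernoulli model is that of \cite{S}: with high probability, all eigenvalues have bounded multiplicity and almost all of them are simple.

A different approach to such questions is arithmetic. Breuillard and Varj\'u \cite{BV} showed how to deduce the irreducibility of a random polynomial from its expected number of roots modulo large primes, assuming the Riemann hypothesis for Dedekind zeta functions. Their method was applied to dense random matrices by Eberhard \cite{E} and by Ferber, Jain, Sah, and Sawhney \cite{FJSS}. Closest to the present note is the work of Bary-Soroker, Garzoni, and Sodin \cite{BGS}, who treated the one-dimensional Anderson model by viewing its transfer matrices as a random walk on $\SL_2 (\F_p)$. Each of these results concerns a single integer matrix. In contrast, a crossing of $H(\lambda)$ might take place at an algebraic coupling of very large degree that depends on $V$.

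Here we prove the non-crossing rule for the Anderson--Bernoulli model in every dimension, with no exceptional coupling other than $\lambda = 0$. In two dimensions our bound on the probability of a crossing is optimal up to a logarithm in the exponent. We also describe the crossings at complex couplings and determine the monodromy of the eigenvalues.

We use two substantial results from the literature, both stated in Section \ref{Modp}. One is the uniform expansion theorem of Breuillard and Gamburd \cite{BG}. The other is the existence of a fixed zero-free half-plane for all Dedekind zeta functions, obtained by Liu \cite{L} as an extension of \cite{O}. The latter is a recent preprint. A reader who prefers not to rely on it may regard its statement as a hypothesis, which is weaker than the Riemann hypothesis for Dedekind zeta functions.

Our results are stated in Section \ref{Results} (see Theorem \ref{main} and Corollary \ref{cube}). Their proof has three steps.

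First, in Section \ref{Reduction} and Section \ref{Arithmetic}, we adapt the method of \cite{BV} to families of matrices. A forbidden coincidence at any complex coupling is defined over a number field, so it reappears modulo many primes. This reduces the theorem to a bound on the expected number of eigenvectors and Jordan chains of $H(\lambda)$ modulo $p$.

Second, in Section \ref{Transfer}, we regard one direction of the cube as time, so that the eigenvector equation modulo $p$ becomes a Markov process with local updates. Its state space has at least $p^{2 L^{d - 1}}$ elements, where $L$ is the side of the cube, and it runs only for time $L$. Thus a spectral gap does not suffice. Instead we count the \emph{defects} of a state, and we interpolate between two estimates involving this count.

Third, in Section \ref{Estimates}, we prove these two estimates. One says that each defect costs a constant factor in bounded time. The other says that the boundary condition has small overlap with states that have few defects.

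\section{Results}

\label{Results}

We define the model in Section \ref{Model}, introduce its discriminant and monodromy group in Section \ref{Crossings}, and state the results in Section \ref{Statements}.

\subsection{The Anderson Model}

\label{Model}

Fix an integer $\Delta \ge 1$ and a finitely supported probability measure $\mu$ on $\Z$ that is not a point mass. Throughout, $c$ and $C$ denote positive constants that depend only on $\mu$ and $\Delta$ and may change from line to line. The same convention applies to constants implicit in $O(\cdot)$.

Let $\Gamma$ be a connected graph with $n \ge 2$ vertices, all of degree at most $\Delta$, and let $L$ be a positive integer. Let $\Lambda = \Gamma \times \{ 1, 2, \ldots , L \}$ be the product graph, in which $(x, t)$ is adjacent to $(x, t \pm 1)$ and to $(y, t)$ for $y \sim x$. It has $N = nL$ vertices. The main example is $\Gamma = \{ 1, \ldots , L \}^{d - 1}$, for which $\Lambda$ is a cube in $\Z^d$.

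Let $V$ be the diagonal matrix whose entries $V(x, t)$, for $(x, t) \in \Lambda$, are independent with law $\mu$. Writing $A_{\Lambda}$ for the adjacency matrix of $\Lambda$, set
\begin{equation*}
H(\lambda) = A_{\Lambda} + \lambda V; \qquad \chi (\lambda, E) = \det \big( E - H(\lambda) \big) \in \Z [\lambda, E].
\end{equation*}

\subsection{Level Crossings and Monodromy}

\label{Crossings}

Denote the eigenvalues of $H(\lambda)$, with multiplicity, by $E_1 (\lambda), \ldots , E_N (\lambda)$. The \emph{discriminant} is
\begin{equation*}
D(\lambda) = \prod_{i < j} \big( E_i (\lambda) - E_j (\lambda) \big)^2 \in \Z [\lambda].
\end{equation*}

\noindent Its complex roots are the \emph{level crossings} of the family. If $D$ is not identically zero, then analytic continuation along loops that avoid these roots permutes the eigenvalues. The resulting permutation group is the \emph{monodromy group}; it coincides with the Galois group of $\chi$ over $\C (\lambda)$.

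\subsection{The Non-Crossing Rule}

\label{Statements}

The coupling $\lambda = 0$ must be excluded below, since the adjacency matrix of a cube has repeated eigenvalues.

\begin{thm}

\label{main}

There exist constants $c, C > 0$ such that, if $L \ge C (\log n)^2$, then the following statements all hold with probability at least $1 - \exp (-c L / \log n)$.

\begin{enumerate}

\item For every $\lambda \in \C \setminus \{ 0 \}$, every eigenspace of $H(\lambda)$ is one-dimensional. In particular, $H(\lambda)$ has $N$ distinct eigenvalues for every real $\lambda \ne 0$.

\item We have $D(\lambda) = \lambda^m D_0 (\lambda)$ for some $m \ge 0$, where $D_0$ is nonconstant and irreducible over $\Q$, and $D_0 (0) \ne 0$.

\item The monodromy group is the full symmetric group $S_N$.

\end{enumerate}

\end{thm}

Since the first statement covers all couplings, it applies to every real potential with two values.

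\begin{cor}

\label{cube}

Fix $d \ge 2$ and $\rho \in (0, 1)$. Mark each site of $\Lambda = \{ 1, \ldots , L \}^d$ independently with probability $\rho$. Let $\mathcal{E}$ be the event that, for some real numbers $a \ne b$, the sum of $A_{\Lambda}$ and the potential equal to $b$ on marked sites and to $a$ elsewhere has a repeated eigenvalue. There exists $c = c(d, \rho) > 0$ such that, for all sufficiently large $L$,
\begin{equation*}
\mathbb{P} [\mathcal{E}] \le \exp (-c L / \log L).
\end{equation*}

\noindent If $d = 2$, then also $\mathbb{P} [\mathcal{E}] \ge \rho^{2L}$ for all $L \ge 2$.

\end{cor}

\begin{proof}[Proof of Corollary \ref{cube} Assuming Theorem \ref{main}]

The operator equals $a + H(b - a)$, where $\mu$ is the Bernoulli law of mean $\rho$. So the upper bound is the case $n = L^{d - 1}$ of Theorem \ref{main}.

Now let $d = 2$. The vector equal to $(-1)^i$ at $(i, i)$ and to $0$ off the diagonal lies in the kernel of $A_{\Lambda}$. So does its reflection, which is supported on the other diagonal. With probability at least $\rho^{2L}$ both diagonals are entirely marked, and then these two vectors are independent eigenvectors with eigenvalue $b$.
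\end{proof}

\begin{rem}

It is asked in \cite{BGS}, for $d = 1$, whether the Galois group of the characteristic polynomial is the symmetric group rather than the alternating group. On the event in Theorem \ref{main}, the Galois group of $\chi (\lambda, \cdot)$ over $\Q (\lambda)$ is $S_N$ for every transcendental $\lambda$. By Hilbert's irreducibility theorem, the same holds for all integers $\lambda$ outside a set of density zero. We do not prove this for an integer coupling fixed in advance.

\end{rem}

\section{Reduction to Counting Modulo Primes}

\label{Reduction}

In Section \ref{Coincidences} we deduce Theorem \ref{main} from four algebraic properties of $\chi$. In Section \ref{Modp} we state the estimate modulo primes from which these properties will follow.

\subsection{Coincidences Among Eigenvalues}

\label{Coincidences}

Let $\mathcal{Z}$ denote the set of pairs $(\lambda, E) \in \C^2$ such that $\lambda \ne 0$ and $E$ is a multiple root of $\chi (\lambda, \cdot)$. If $D \not\equiv 0$, then $\mathcal{Z}$ is a finite subset of $\overline{\Q}^2$ that is stable under the absolute Galois group of $\Q$.

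\begin{prop}

\label{coincidences}

There exist $c, C > 0$ such that, if $L \ge C (\log n)^2$, then with probability at least $1 - \exp (-c L / \log n)$ the potential $V$ is not constant and the following hold.

\begin{enumerate}

\item[(a)] For every $\lambda \in \C \setminus \{ 0 \}$, every eigenspace of $H(\lambda)$ is one-dimensional.

\item[(b)] For every $\lambda \in \C \setminus \{ 0 \}$, the polynomial $\chi (\lambda, \cdot)$ has at least $N - 1$ distinct roots.

\item[(c)] The set $\mathcal{Z}$ is a single Galois orbit.

\item[(d)] The Galois group of $\chi (1, \cdot)$ over $\Q$ is $2$-transitive on the roots.

\end{enumerate}

\end{prop}

Since $H(1)$ is real symmetric, (a) implies that $D(1) \ne 0$. We will also use the following deterministic fact.

\begin{lem}

\label{simpleroot}

Suppose that $V$ is not constant, that $D \not\equiv 0$, and that \textup{(b)} holds. Then $D$ has a simple nonzero root, and the monodromy around this root is a transposition.

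\end{lem}

\begin{proof}

Let $\lambda_0 \ne 0$ be a root of $D$. By (b), $N - 2$ of the eigenvalues are analytic near $\lambda_0$. The other two have the form $g(\lambda) \pm \sqrt{h(\lambda)}$, where $g$ and $h$ are analytic and $h$ vanishes at $\lambda_0$ to the same order as $D$. If this order is one, then the monodromy is a transposition.

Suppose instead that every nonzero root of $D$ is multiple. Then the derivatives $E_j' (\lambda)$ are bounded near each such root. By Rellich's theorem on Hermitian families (see Section II.6 of \cite{K}), the $E_j$ can be chosen analytic near $0$. The same theorem, applied to $V + \lambda^{-1} A_{\Lambda}$, shows that $\lambda^{-1} E_j (\lambda)$ can be chosen analytic in $\lambda^{-1}$ near $\infty$. Hence the $E_j'$ are bounded near $0$ and near $\infty$ as well.

The elementary symmetric functions of $E_1', \ldots , E_N'$ are therefore bounded and holomorphic off a finite set, so they are constant. It follows that each $E_j$ is an affine function of $\lambda$. For real $\lambda$, the largest eigenvalue of $H(\lambda)$ is simple by the Perron--Frobenius theorem. Thus it is given by the same affine function on the whole real line. However, its slope tends to $\max V$ as $\lambda \rightarrow \infty$ and to $\min V$ as $\lambda \rightarrow -\infty$. This contradicts the assumption that $V$ is not constant.
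\end{proof}

\begin{proof}[Proof of Theorem \ref{main} Assuming Proposition \ref{coincidences}]

The first statement is (a). By (c), the nonzero roots of $D$ are Galois conjugate to one another. By Lemma \ref{simpleroot} one of them is simple, so all of them are. This proves the second statement.

Let $G$ be the Galois group of $\chi$ over the rational function field $\Q (\lambda)$. Since $D(1) \ne 0$, it contains the Galois group of $\chi (1, \cdot)$ as a permutation subgroup. So $G$ is $2$-transitive by (d). The monodromy group is a normal subgroup of $G$, and it contains a transposition by Lemma \ref{simpleroot}. Hence it contains every transposition, which proves the third statement.
\end{proof}

\subsection{Eigenvectors Modulo Primes}

\label{Modp}

We now state the two external results. The first is the main theorem of \cite{BG}, with the spectral gap of the Cayley graph written in its equivalent form for unitary representations.

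\begin{thm}[\cite{BG}]

\label{expansion}

There is an absolute constant $\kappa > 0$ such that, for every $X \ge 2$, all but at most $X^{1 / 2}$ primes $p \le X$ have the following property. If $g_1, g_2$ generate $\SL_2 (\F_p)$, and $F$ is a vector in a unitary representation $\pi$ of this group, then
\begin{equation}
\label{kazhdan}
\max_{g \in \SL_2 (\F_p)} \| \pi (g) F - F \| \le \kappa^{-1} \max_{i = 1, 2} \| \pi (g_i) F - F \|.
\end{equation}

\end{thm}

We call primes with this property \emph{expanding}.

\begin{thm}[{\cite[Corollary 19.2]{L}}]

\label{zerofree}

There is an absolute constant $\delta \in (0, 1 / 2]$ such that, for every number field $K$, the Dedekind zeta function $\zeta_K (s)$ has no zero with $\operatorname{Re} s > 1 - \delta$.

\end{thm}

Let $p$ be a prime, and let $q \in \F_p [E]$ be a product of at least one and at most four monic linear factors, not necessarily distinct. Set $R = \F_p [E] / (q)$, and continue to write $E$ for the image of $E$ in $R$. A vector with entries in $R$ is \emph{primitive} if its entries generate the unit ideal.

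\begin{prop}

\label{moment}

There exists a constant $C_1$ such that the following holds. Let $p \ge C_1 n^2$ be an expanding prime, and suppose that $L \ge C_1 \log p \log n$. Then, for every $\lambda \in \F_p^{\times}$ and every $q$ as above,
\begin{equation*}
\mathbb{E} \Big[ \# \big\{ v \in R^{\Lambda} : v \text{ is primitive and } H(\lambda) v = E v \big\} \Big] \le 1 + \frac{C_1}{p}.
\end{equation*}

\end{prop}

The left side is an expected number of surjections, of the kind used by Wood \cite{W} in the study of cokernels. Indeed, view $\F_p^{\Lambda}$ as an $\F_p [E]$-module on which $E$ acts by $H(\lambda)$. Since $H(\lambda)$ is symmetric, the values of a module surjection $\F_p^{\Lambda} \rightarrow R$ on the standard basis form a primitive solution of $H(\lambda) v = Ev$. Such a surjection exists if $q$ divides the minimal polynomial $m_{p, \lambda}$ of $H(\lambda)$ over $\F_p$. Its multiples by the units of $R$ are distinct, so under the assumptions of Proposition \ref{moment} we have
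\begin{equation}
\label{divides}
\mathbb{P} \big[ q \text{ divides } m_{p, \lambda} \big] \le \frac{1 + C_1 / p}{|R^{\times}|}.
\end{equation}

We derive Proposition \ref{coincidences} from Proposition \ref{moment} in Section \ref{Arithmetic}. We prove Proposition \ref{moment} in Section \ref{Transfer} and Section \ref{Estimates}, without using Theorem \ref{zerofree}.

\section{Proof of Proposition \ref{coincidences}}

\label{Arithmetic}

\subsection{Averages Over Primes}

\label{Averages}

Set
\begin{equation*}
X = \exp \bigg( \frac{L}{2 C_1 \log n} \bigg).
\end{equation*}

\noindent If $L \ge C (\log n)^2$, then $L / \log n$ is at least $C \log n$ and also at least $\sqrt{CL}$. So, by taking $C$ large, we may assume that $X$ exceeds any fixed power of $N$. In particular, Proposition \ref{moment} applies to all expanding primes in $[X, 2X]$.

We call a quantity \emph{negligible} if its absolute value is at most $N^C X^{-c}$ for some constants $c, C$. The letter $\varepsilon$ denotes a deterministic, positive, negligible quantity that may change from line to line. It suffices to show that each assertion of Proposition \ref{coincidences} fails with negligible probability. This is clear for the assertion that $V$ is not constant.

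Fix a smooth function $\psi \ge 0$ of integral $1$ that is supported in $[1, 2]$. For a function $F$ on the primes, define
\begin{equation*}
\langle F \rangle = \frac{1}{X} \sum_{p \text{ expanding}} \psi \Big( \frac{p}{X} \Big) F(p) \log p.
\end{equation*}

A \emph{reduction} of a point $y \in \overline{\Q}^k$ modulo $p$ will mean its image under a ring homomorphism $\Z [y_1, \ldots , y_k] \rightarrow \F_p$ that keeps nonzero coordinates nonzero and distinct coordinates distinct. The next lemma is a version of the counting principle of \cite{BV}.

\begin{lem}

\label{orbits}

We have $\langle 1 \rangle = 1 + O(X^{-\delta / 2})$. Moreover, let $U \ge 2$ and $k \le 3$, and let $\mathcal{Y} \subset \overline{\Q}^k$ be a union of $s$ Galois orbits with $|\mathcal{Y}| \le U$. Suppose that there is an integer $b \in [1, e^U]$ such that $b y_i$ is an algebraic integer of modulus at most $e^U$, for every $y \in \mathcal{Y}$ and every $i$. Then there are sets $\mathcal{Y} (p) \subseteq \F_p^k$, consisting of reductions of points of $\mathcal{Y}$, such that
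\begin{equation*}
|\mathcal{Y} (p)| \le |\mathcal{Y}|; \qquad \big\langle |\mathcal{Y} (p)| \big\rangle = s + O(U^5 X^{-\delta / 2}).
\end{equation*}

\end{lem}

\begin{proof}

There are fewer than $U^2 / 2$ pairs of points in $\mathcal{Y}$. So we can choose integers $a_i \in [0, U^2]$ for which $\beta (y) = b \sum_i a_i y_i$ is injective on $\mathcal{Y}$. Then $\beta (y)$ is an algebraic integer that generates the field $K_y = \Q (y)$. The polynomial $\Theta (z) = \prod_{y \in \mathcal{Y}} \big( z - \beta (y) \big)$ has integer coefficients and $\log |\disc \Theta| = O(U^3)$. Since $\disc K_y$ divides $\disc \Theta$, it obeys the same bound.

Let $b'$ be the product of $b$, of $\disc \Theta$, and of all nonzero numbers of the form $b y_i$ or $b (y_i - y_j)$, as $y$ ranges over $\mathcal{Y}$. This is a nonzero integer with $\log |b'| = O(U^3)$. If $p$ divides $b'$, let $\mathcal{Y} (p)$ be empty. Otherwise, take one point $y$ from each orbit, reduce it modulo each prime $\mathfrak{p}$ of $K_y$ of norm $p$, and let $\mathcal{Y} (p)$ be the set of results. These are reductions in the sense above. By Dedekind's factorization theorem, the map $(y, \mathfrak{p}) \mapsto \beta (y) \bmod \mathfrak{p}$ is a bijection onto the set of roots of $\Theta$ in $\F_p$. Hence $|\mathcal{Y} (p)|$ equals the number of pairs $(y, \mathfrak{p})$, and it is at most $|\mathcal{Y}|$.

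It remains to count the primes of a field $K = K_y$. By Theorem \ref{zerofree}, the line $\operatorname{Re} z = 1 - \delta / 2$ is at distance at least $\delta / 2$ from every zero of $\zeta_K$. The local zero count and partial fraction expansion in Proposition 5.7 of \cite{IK} then give, on this line,
\begin{equation*}
\frac{\zeta_K'}{\zeta_K} (z) = O \big( \log |\disc K| + [K : \Q] \log (2 + |z|) \big).
\end{equation*}

\noindent The Mellin transform of $\psi$ is entire and decays rapidly on vertical lines. Mellin inversion and a shift of the contour past the pole at $z = 1$ yield
\begin{equation*}
\sum_{\mathfrak{p}} \sum_{j \ge 1} \psi \bigg( \frac{(\Nm \mathfrak{p})^j}{X} \bigg) \log \Nm \mathfrak{p} = X + O(U^3 X^{1 - \delta / 2}).
\end{equation*}

\noindent The terms for which $(\Nm \mathfrak{p})^j$ is not prime contribute $O(U X^{1 / 2} \log X)$. By Theorem \ref{expansion}, so do the terms above primes that are not expanding. The terms above divisors of $b'$ contribute $O(U^4 \log X)$. Summing over the $s \le U$ orbits proves the second assertion, and the case $K = \Q$ proves the first.
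\end{proof}

We will apply Lemma \ref{orbits} only with $U = N^C \log X$, for which its error is negligible. Let us check that this choice covers the points that arise. If $\lambda$ is an integer in $[1, 2 X^2]$, then the eigenvalues of $H(\lambda)$ are algebraic integers of modulus $O(X^2)$, and we take $b = 1$.

Next, suppose that $D \not\equiv 0$. Its degree is at most $N^2$. Since $|D| \le \exp (C N^2)$ on the unit circle, its coefficients are at most $\exp (C N^2)$ in modulus. Let $b$ be the modulus of its leading coefficient. If $D(\lambda) = 0$ and $E$ is an eigenvalue of $H(\lambda)$, then $b \lambda$ and $b E$ are algebraic integers of modulus at most $\exp (C N^2)$. There are at most $N^3$ such pairs $(\lambda, E)$, and at most $N^4$ such triples $(\lambda, E, E')$.

\subsection{Excluding Coincidences}

\label{Excluding}

Here we prove (a) and (b). All primes $p$ in the rest of Section \ref{Arithmetic} are expanding and lie in $[X, 2X]$.

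For $\lambda \in \F_p$, let $r(p, \lambda)$ be the number of distinct roots of $\chi (\lambda, \cdot)$ in $\F_p$. Let $\ell (p, \lambda)$ be the number of lines in $\F_p^{\Lambda}$ spanned by an eigenvector of $H(\lambda)$. Set
\begin{equation*}
\overline{r} (p) = \frac{1}{p} \sum_{\lambda \in \F_p^{\times}} r(p, \lambda); \qquad \overline{\ell} (p) = \frac{1}{p} \sum_{\lambda \in \F_p^{\times}} \ell (p, \lambda).
\end{equation*}

\noindent Let $I(p)$ be the indicator of the event that $\dim \ker (H(\lambda) - E) \ge 2$ for some $\lambda \in \F_p^{\times}$ and $E \in \F_p$. Such an eigenspace contains at least $p + 1$ lines but accounts for only one root. Therefore,
\begin{equation}
\label{linesroots}
I(p) \le \overline{\ell} (p) - \overline{r} (p).
\end{equation}

Proposition \ref{moment} with $\deg q = 1$ gives $\mathbb{E} [\ell (p, \lambda)] \le \frac{p}{p - 1} (1 + C_1 / p)$ for $\lambda \ne 0$. Hence $\mathbb{E} \langle \overline{\ell} \rangle \le 1 + \varepsilon$.

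To bound $\langle \overline{r} \rangle$ from below, let $t$ be an integer in $[1, \lceil X^2 \rceil]$. Lemma \ref{orbits}, applied to the set of roots of $\chi (t, \cdot)$, gives $\langle r(p, t) \rangle \ge 1 - \varepsilon$ for every potential. The mean of $r(p, t)$ over these $t$ is at most $\overline{r} (p) + 3N / X$, because each residue class contains at most $\lceil X^2 \rceil / p + 1$ of them and $r \le N$. Hence $\langle \overline{r} \rangle \ge 1 - \varepsilon$ for every potential. With \eqref{linesroots}, this shows that
\begin{equation}
\label{ismall}
\mathbb{E} \langle I \rangle \le \varepsilon.
\end{equation}

Suppose that (a) fails at the point $(\lambda, E)$. If $D \not\equiv 0$, then $\lambda$ is a root of $D$. If $D \equiv 0$, then we may take $\lambda = 1$, since $H(1)$ is diagonalizable. In either case Lemma \ref{orbits} applies to the Galois orbit $\mathcal{Y}$ of $(\lambda, E)$. All minors of $H(\lambda) - E$ of size $N - 1$ vanish, and this is preserved by conjugation and by reduction. So $I(p) \ge N^{-3} |\mathcal{Y} (p)|$, and thus $\langle I \rangle \ge N^{-3} / 2$. By \eqref{ismall} and Markov's inequality, (a) fails with negligible probability.

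For (b), consider the polynomials
\begin{equation}
\label{twotypes}
q(E) = (E - u)^3; \qquad q(E) = (E - u)^2 (E - u')^2.
\end{equation}

\noindent Let $I' (p)$ be the indicator of the event that one of them, with $u, u' \in \F_p$, divides $m_{p, \lambda}$ for some $\lambda \in \F_p^{\times}$. Since $|R^{\times}| \ge p^{\deg q} / 2$, the bound \eqref{divides} gives
\begin{equation*}
\mathbb{E} [I' (p)] \le C (p^2 \cdot p^{-3} + p^3 \cdot p^{-4}) \le \varepsilon.
\end{equation*}

\noindent If $I(p) = 0$ and $\lambda \in \F_p^{\times}$, then each eigenvalue of $H(\lambda)$ in $\F_p$ has a single Jordan block. Consequently,
\begin{equation}
\label{samemultiplicity}
\text{if } I(p) = 0, \text{ then each } u \in \F_p \text{ has the same multiplicity in } \chi (\lambda, \cdot) \text{ as in } m_{p, \lambda}.
\end{equation}

Suppose that (a) holds and (b) fails. Then $D \not\equiv 0$, and for some root $\lambda \ne 0$ of $D$ the polynomial $\chi (\lambda, \cdot)$ has a divisor of one of the forms \eqref{twotypes}, with $u, u' \in \overline{\Q}$. Let $\mathcal{Y}$ be the Galois orbit of $(\lambda, u)$ or of $(\lambda, u, u')$, respectively. This divisibility is preserved by conjugation and by reduction, so \eqref{samemultiplicity} gives $I(p) + I' (p) \ge N^{-4} |\mathcal{Y} (p)|$. Thus $\langle I + I' \rangle \ge N^{-4} / 2$, which again has negligible probability.

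\subsection{Counting Galois Orbits}

\label{Counting}

Here we prove (c) and (d). Let $\mathcal{A}$ be the event that $V$ is not constant and that (a) and (b) hold. We have shown that $\mathbb{P} [\mathcal{A}] \ge 1 - \varepsilon$.

Suppose that $W \ge 0$ is a random variable with $\mathbb{E} [W] \le 1 + \varepsilon$. Suppose also that, on $\mathcal{A}$, we have $W \ge s - \varepsilon$ for some random integer $s \ge 1$. Then
\begin{equation}
\label{oneorbit}
\mathbb{P} \big[ \mathcal{A} \cap \{ s \ge 2 \} \big] \le \mathbb{E} [W] - (1 - \varepsilon) \mathbb{P} [\mathcal{A}] \le 3 \varepsilon.
\end{equation}

For (c), let $s$ be the number of Galois orbits in $\mathcal{Z}$. On $\mathcal{A}$ we have $s \ge 1$, by Lemma \ref{simpleroot}. Let $z(p)$ be the number of pairs $(\lambda, u) \in \F_p^{\times} \times \F_p$ for which $(E - u)^2$ divides $m_{p, \lambda}$. There are $p(p - 1)$ candidate pairs, and $|R^{\times}| = p(p - 1)$ for each. So \eqref{divides} gives $\mathbb{E} [z(p)] \le 1 + C_1 / p$. On $\mathcal{A}$, \eqref{samemultiplicity} gives $z(p) + N^3 I(p) \ge |\mathcal{Z} (p)|$. By Lemma \ref{orbits} and \eqref{ismall}, we may apply \eqref{oneorbit} with $W = \langle z + N^3 I \rangle$. This proves (c).

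For (d), let $\mathcal{Y}$ be the set of ordered pairs of distinct roots of $\chi (1, \cdot)$, and let $s$ be its number of Galois orbits. On $\mathcal{A}$ there are $N \ge 2$ distinct roots, so $s \ge 1$. Writing $r = r(p, 1)$, we have $r (r - 1) \ge |\mathcal{Y} (p)|$. The bound \eqref{divides}, for $q = (E - u) (E - u')$ with $u \ne u'$, gives
\begin{equation*}
\mathbb{E} \big[ r (r - 1) \big] \le \frac{p (p - 1)}{(p - 1)^2} \Big( 1 + \frac{C_1}{p} \Big) \le 1 + \varepsilon.
\end{equation*}

\noindent So \eqref{oneorbit} applies with $W = \langle r (r - 1) \rangle$. This proves (d) and completes the proof of Proposition \ref{coincidences}. \qed

\section{The Transfer Operator}

\label{Transfer}

For the rest of this note, fix $p$, $\lambda$, and $q$ as in Proposition \ref{moment}, with $C_1$ sufficiently large. Subtracting a constant from $V$ only translates the roots of $q$, so we may assume that $\mu (0) > 0$. Fix $j_0 \ne 0$ with $\mu (j_0) > 0$. We may assume that $p$ is odd and larger than $|j_0|$. The ring $R$ is a product of at most four local rings of the form $\F_p [\varpi] / (\varpi^k)$. It has at most $p^4$ elements and at most $16$ ideals.

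\subsection{The Eigenvector Equation as a Markov Process}

\label{Process}

Let $\mathcal{V} = R^{\Gamma} \times R^{\Gamma}$, with the symplectic form
\begin{equation*}
\omega \big( (a, b), (a', b') \big) = \sum_{x \in \Gamma} (a_x b_x' - b_x a_x').
\end{equation*}

\noindent Denote the standard basis vectors of the first factor by $e_x$ and those of the second by $f_x$, so that $\omega (e_x, f_x) = 1$. For $B \subseteq \Gamma$, let $\mathcal{V}_B$ be the span of the $e_x$ and $f_x$ with $x \in B$. For $u \in \mathcal{V}$ and $r \in R$, define the \emph{transvection} $\tau_u^r \in \Sp (\mathcal{V})$ by $\tau_u^r (z) = z + r \omega (u, z) u$. Then $g \tau_u^r g^{-1} = \tau_{gu}^r$ for every $g \in \Sp (\mathcal{V})$.

Write $v \in R^{\Lambda}$ as a sequence of layers $v_1, \ldots , v_L \in R^{\Gamma}$, and set $v_0 = v_{L + 1} = 0$. The equation $H(\lambda) v = Ev$ is equivalent to $(v_t, v_{t + 1}) = M_t (v_{t - 1}, v_t)$ for $1 \le t \le L$, where
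\begin{equation*}
M_t = M \prod_{x \in \Gamma} \tau_{e_x}^{\lambda V(x, t)}; \qquad M(a, b) = \big( b, (E - A_{\Gamma}) b - a \big).
\end{equation*}

\noindent Here $A_{\Gamma}$ is the adjacency matrix of $\Gamma$, and $M \in \Sp (\mathcal{V})$.

Equip $\mathcal{V}$ with counting measure. The group $\Sp (\mathcal{V})$ acts unitarily on $\ell^2 (\mathcal{V}) = \bigotimes_{x \in \Gamma} \ell^2 (R^2)$ by $\pi (g) F = F \circ g^{-1}$. The \emph{transfer operator} is the contraction $T = \mathbb{E} [\pi (M_t)]$. Let $\mathcal{L} = 0 \times R^{\Gamma}$ and $\mathcal{L}' = R^{\Gamma} \times 0$, and let $\mathcal{O} \subset \mathcal{V}$ be the set of primitive vectors. A solution $v$ is primitive if and only if $(v_L, 0)$ is. Hence the expectation in Proposition \ref{moment} equals the inner product
\begin{equation}
\label{expectation}
\big( T^L \one_{\mathcal{L}}, \one_{\mathcal{L}' \cap \mathcal{O}} \big).
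\end{equation}

We will take time steps three at a time. Observe that $M e_x = -f_x$, and define
\begin{equation*}
w_x = M^{-1} e_x = f_x + E e_x - \sum_{y \sim x} e_y; \qquad \mathsf{m} (u) = \sum_{j \in \Z} \mu (j) \pi (\tau_u^{\lambda j}).
\end{equation*}

\noindent Moving the factors of $M$ to the two ends of $M_3 M_2 M_1$, we find that
\begin{equation}
\label{threesteps}
T^3 = \pi (M^2) S \pi (M), \qquad \text{where} \qquad S = \prod_{x \in \Gamma} \mathsf{m} (w_x) \prod_{x \in \Gamma} \mathsf{m} (e_x) \prod_{x \in \Gamma} \mathsf{m} (f_x).
\end{equation}

\noindent Within each of the three products, the factors commute.

\subsection{Labels and Defects}

\label{Defects}

For an ideal $\mathfrak{a}$ of $R$ and a nonempty set $B \subseteq \Gamma$, let $\mathcal{O}_{\mathfrak{a}} (B)$ be the set of vectors in $\mathcal{V}_B$ whose entries generate $\mathfrak{a}$. When $B$ is a single site, we write $o_{\mathfrak{a}} \subseteq R^2$ for this set. Counting in each local factor of $R$ gives
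\begin{equation}
\label{sizeo}
|o_{\mathfrak{a}}| \ge (1 - 4 p^{-2}) |\mathfrak{a}|^2.
\end{equation}

Let $\varphi_{\mathfrak{a}} = |o_{\mathfrak{a}}|^{-1 / 2} \one_{o_{\mathfrak{a}}}$. These functions are orthonormal in $\ell^2 (R^2)$. Let $\Pi^{\mathfrak{a}}$ be the orthogonal projection onto $\varphi_{\mathfrak{a}}$, and let $\Pi^{\star} = 1 - \sum_{\mathfrak{a}} \Pi^{\mathfrak{a}}$.

\begin{definition}

A \emph{labeling} $\sigma$ assigns to each $x \in \Gamma$ either an ideal of $R$ or the symbol $\star$. Let $B_x$ consist of $x$ and its neighbors. The site $x$ is a \emph{defect} of $\sigma$ unless $\sigma$ assigns one and the same ideal to all sites of $B_x$. Let $d(\sigma)$ be the number of defects, and set
\begin{equation*}
\Pi^{\sigma} = \bigotimes_{x \in \Gamma} \Pi^{\sigma_x}; \qquad \mathcal{N} = \sum_{\sigma} d(\sigma) \Pi^{\sigma}.
\end{equation*}

\end{definition}

The $\Pi^{\sigma}$ are mutually orthogonal projections with sum $1$. We need two more projections on $\ell^2 (\mathcal{V}_B)$, which we extend by the identity on the remaining sites. Let $P_B$ project onto the span of the functions $\one_{\mathcal{O}_{\mathfrak{a}} (B)}$, and let $G_B$ project onto the span of the functions $\varphi_{\mathfrak{a}}^{\otimes B}$. The $G_B$ commute with one another, and
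\begin{equation*}
\mathcal{N} = \sum_{x \in \Gamma} (1 - G_{B_x}).
\end{equation*}

\noindent Since $\Gamma$ is connected, $G_{\Gamma}$ is the projection onto the kernel of $\mathcal{N}$.

Both $P_B$ and $G_B$ restrict to projections of rank one on each subspace $\ell^2 \big( \mathcal{O}_{\mathfrak{a}} (B) \big)$. By \eqref{sizeo}, the squared cosine of the angle between their ranges there is $|o_{\mathfrak{a}}|^{|B|} / |\mathcal{O}_{\mathfrak{a}} (B)| \ge 1 - 4 |B| p^{-2}$. Hence
\begin{equation}
\label{pg}
\| P_B - G_B \| \le 2 |B|^{1 / 2} p^{-1}.
\end{equation}

The following two propositions are proved in Section \ref{Estimates}.

\begin{prop}

\label{decay}

There exist constants $\theta \in [1 / 2, 1)$ and $C$ such that, for every $F \in \ell^2 (\mathcal{V})$,
\begin{equation*}
\| S F \| \le e^{Cn / p} \| \theta^{\mathcal{N}} F \|.
\end{equation*}

\end{prop}

\begin{prop}

\label{overlap}

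For every $g \in \Sp (\mathcal{V})$, we have $\| p^{-5 \mathcal{N}} \one_{g \mathcal{L}} \| \le 6$.

\end{prop}

\subsection{Proof of Proposition \ref{moment}}

\label{ProofMoment}

The norm of $\one_{\mathcal{L}}$ can be as large as $p^{2n}$. We first show that it becomes $O(p)$ after $O(\log p \log n)$ steps.

Let $a_j = \| T^{3j} \one_{\mathcal{L}} \|$, and define $\alpha \in (0, 1)$ by $\theta = p^{-5 \alpha}$, so that $\alpha^{-1} = O(\log p)$. The function $F = \pi (M) T^{3j} \one_{\mathcal{L}}$ has norm $a_j$ and is a convex combination of functions $\one_{g \mathcal{L}}$. H\"older's inequality in the spectral decomposition of $\mathcal{N}$, followed by Proposition \ref{overlap}, gives
\begin{equation*}
\| \theta^{\mathcal{N}} F \| \le \| F \|^{1 - \alpha} \| p^{-5 \mathcal{N}} F \|^{\alpha} \le a_j^{1 - \alpha} 6^{\alpha}.
\end{equation*}

\noindent By \eqref{threesteps} and Proposition \ref{decay}, it follows that $\log (a_{j + 1} / 6) \le (1 - \alpha) \log (a_j / 6) + Cn / p$. Therefore,
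\begin{equation*}
\log (a_j / 6) \le 2n (1 - \alpha)^j \log p + \frac{Cn}{\alpha p}.
\end{equation*}

\noindent The last term is at most $1$, since $p \ge C_1 n^2$. So, setting $t = 3 \lceil \alpha^{-1} \log (2n) \rceil = O(\log p \log n)$, we obtain
\begin{equation}
\label{normsmall}
\| T^t \one_{\mathcal{L}} \| \le 17 p.
\end{equation}

The involution $(a, b) \mapsto (b, a)$ exchanges $\mathcal{L}$ with $\mathcal{L}'$ and conjugates each transfer matrix to its inverse. Thus it conjugates $T$ to $T^*$. Since $T^*$ preserves nonnegativity, we also have
\begin{equation}
\label{adjointsmall}
\| (T^*)^t \one_{\mathcal{L}' \cap \mathcal{O}} \| \le \| (T^*)^t \one_{\mathcal{L}'} \| \le 17 p.
\end{equation}

Now let $P = P_{\Gamma}$. The sets $\mathcal{O}_{\mathfrak{a}} (\Gamma)$ are invariant under $\Sp (\mathcal{V})$, so $\pi (g) P = P \pi (g) = P$ for all $g$. If $PF = 0$, then \eqref{pg} gives
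\begin{equation*}
\| \theta^{\mathcal{N}} F \|^2 \le \theta^2 \| F \|^2 + \| G_{\Gamma} F \|^2 \le (\theta^2 + 4 n p^{-2}) \| F \|^2.
\end{equation*}

\noindent By \eqref{threesteps} and Proposition \ref{decay}, we deduce that $\| T^3 (1 - P) \| \le (1 + \theta) / 2$. Since $L \ge C_1 \log p \log n$, this implies that $\| T^{L - 2t} (1 - P) \| \le p^{-3}$.

Finally, the expectation \eqref{expectation} equals
\begin{equation*}
\big( P \one_{\mathcal{L}}, \one_{\mathcal{L}' \cap \mathcal{O}} \big) + \big( T^{L - 2t} (1 - P) T^t \one_{\mathcal{L}}, (T^*)^t \one_{\mathcal{L}' \cap \mathcal{O}} \big).
\end{equation*}

\noindent By \eqref{normsmall} and \eqref{adjointsmall}, the second term is at most $17^2 / p$. The first term is
\begin{equation*}
\frac{|\mathcal{L} \cap \mathcal{O}| \, |\mathcal{L}' \cap \mathcal{O}|}{|\mathcal{O}|} \le \frac{|R|^{2n}}{|\mathcal{O}|} \le (1 - p^{-2n})^{-4} \le 1 + \frac{1}{p}.
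\end{equation*}

\noindent This proves Proposition \ref{moment}. \qed

\section{Proofs of Proposition \ref{decay} and Proposition \ref{overlap}}

\label{Estimates}

In Section \ref{Generation} we show that the transvections near one site generate the local symplectic group in a bounded number of steps. We use this in Section \ref{ProofDecay} to prove Proposition \ref{decay}, and we prove Proposition \ref{overlap} in Section \ref{ProofOverlap}.

\subsection{Generating the Local Symplectic Group}

\label{Generation}

Fix $x \in \Gamma$, and write $B = B_x$ and $w = w_x$. Since $\Gamma$ is connected and $n \ge 2$, the site $x$ has a neighbor. For $y \in B$, let $\Sigma_y \cong \SL_2 (\F_p)$ be the group generated by $\tau_{e_y}^1$ and $\tau_{f_y}^1$; it acts only on the site $y$. Let $\Sigma$ be the union of these groups and of $\{ \tau_w^s : s \in \F_p \}$.

The next lemma is a quantitative analog of the theorem of Goldsheid and Margulis \cite{GM} that the transfer matrices of a strip generate a Zariski dense subgroup of the symplectic group. The use of bounded generation to obtain spectral gaps is due to Shalom \cite{Sh}.

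\begin{lem}

\label{generation}

Every element of $\Sp (\mathcal{V}_B)$ is a product of at most $C$ elements of $\Sigma$.

\end{lem}

\begin{proof}

Call an element \emph{short} if it is a product of $O(1)$ elements of $\Sigma$. The argument below has a bounded number of steps, so the implicit constant depends only on $\Delta$.

For $u, u' \in \mathcal{V}_B$ with $\omega (u, u') = 0$, define the Eichler transformation
\begin{equation}
\label{eichler}
Y(u, u') = \tau_{u + u'}^{1 / 2} \tau_{u - u'}^{-1 / 2}, \qquad \text{that is,} \qquad Y(u, u') z = z + \omega (u, z) u' + \omega (u', z) u.
\end{equation}

\noindent It is symmetric in $u$ and $u'$. For $r \in R$ and $g \in \Sp (\mathcal{V}_B)$, we have $Y(ru, u') = Y(u, ru')$, $Y(u, ru) = \tau_u^{2r}$, and $g Y(u, u') g^{-1} = Y(gu, gu')$. A direct computation also gives
\begin{equation}
\label{heisenberg}
Y(u, u') Y(u, u'') = Y \big( u, u' + u'' + \tfrac{1}{2} \omega (u', u'') u \big).
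\end{equation}

\noindent The elementary symplectic matrices are the $Y(u, ru')$, where $r \in R$ and $u, u'$ are standard basis vectors (possibly equal) with $\omega (u, u') = 0$. By Gaussian elimination in each local factor of $R$, every element of $\Sp (\mathcal{V}_B)$ is a product of $O(1)$ of them. So it suffices to show that they are short.

Let $\mathcal{B}$ be the set of vectors $e_y$ and $f_y$ with $y \sim x$. Call $\xi \in R e_x + R f_x$ \emph{reachable} if $Y(\eta, \xi)$ is short for every $\eta \in \mathcal{B}$. We claim that, if $\xi$ and $\xi'$ are reachable, then so are
\begin{equation}
\label{closure}
g \xi \quad (g \in \Sigma_x); \qquad s \xi \quad (s \in \F_p); \qquad \xi + \xi'.
\end{equation}

\noindent For the first, conjugate by $g$. For the second, if $s \ne 0$, conjugate by an element of the appropriate $\Sigma_y$ that sends $\eta$ to $s \eta$. For the third, \eqref{heisenberg} gives $Y(\eta, \xi) Y(\eta, \xi')^2 Y(\eta, \xi) = Y(\eta, 2 \xi + 2 \xi')$, and we then multiply by $1 / 2$.

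Next we show that $\zeta = f_x + E e_x$ is reachable. Let $\eta$ be of the form $\sum_{y \sim x} s_y e_y$ or $\sum_{y \sim x} s_y f_y$, with all $s_y \in \F_p^{\times}$. Conjugating $\tau_w^s$ by elements of the groups $\Sigma_y$ with $y \sim x$, we see that $\tau_{\zeta + \eta}^s$ and $\tau_{\zeta - \eta}^s$ are short for all $s \in \F_p$. By \eqref{eichler}, $Y(\zeta, \eta)$ is short. Since $p$ is odd, each element of $\mathcal{B}$ is a sum of two such vectors $\eta$ of the same form. Two vectors of the same form are orthogonal, so \eqref{heisenberg} shows that $\zeta$ is reachable.

By \eqref{closure}, $e_x = \tau_{e_x}^1 \zeta - \zeta$ is reachable. Hence so are $f_x$ and $E e_x = \zeta - f_x$.

Now suppose that $r e_x$ and $r' e_x$ are reachable, and let $y \sim x$. By \eqref{heisenberg},
\begin{equation}
\label{commutator}
Y(e_x, r e_y) Y(e_x, r' f_y) Y(e_x, -r e_y) Y(e_x, -r' f_y) = Y(e_x, r r' e_x),
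\end{equation}

\noindent so the right side is short. It fixes each $\eta \in \mathcal{B}$ and sends $f_x$ to $f_x + 2 r r' e_x$. Conjugating $Y(\eta, f_x)$ by it and using \eqref{closure}, we find that $r r' e_x$ is reachable. As $1, E, E^2, E^3$ span $R$ over $\F_p$, it follows that every vector of $R e_x + R f_x$ is reachable.

By \eqref{commutator} with $r' = 1$, the elements $Y(e_x, r e_x)$ are short, and so are their conjugates $Y(f_x, r f_x)$. It remains to treat $Y(\eta', r \eta)$ for orthogonal $\eta, \eta' \in \mathcal{B}$. The short element $g = Y(e_x, r \eta)$ fixes $\eta'$ and sends $f_x$ to $f_x + r \eta$. Hence $Y(\eta', r \eta) = g Y(\eta', f_x) g^{-1} Y(\eta', -f_x)$ is short.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}

\label{ProofDecay}

We first bound the part of $S$ that acts near one site, and then combine many such parts. The second step is in the spirit of the detectability lemma of Aharonov, Arad, Landau, and Vazirani \cite{AALV}. Define
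\begin{equation*}
S_x = \mathsf{m} (w_x) \prod_{y \in B_x} \mathsf{m} (e_y) \prod_{y \in B_x} \mathsf{m} (f_y),
\end{equation*}

\noindent which acts only on the sites of $B_x$.

\begin{lem}

\label{local}

There exist constants $\vartheta \in [1 / 2, 1)$ and $C$ such that $S_x^* S_x \le (1 + C / p) \vartheta^{1 - G_{B_x}}$.

\end{lem}

\begin{proof}

For any $u$ and $F$, expanding the square gives
\begin{equation}
\label{loss}
\begin{aligned}
\| F \|^2 - \| \mathsf{m} (u) F \|^2 & = \frac{1}{2} \sum_{j, j'} \mu (j) \mu (j') \big\| \pi (\tau_u^{\lambda j}) F - \pi (\tau_u^{\lambda j'}) F \big\|^2 \\
& \ge \mu (0) \sum_j \mu (j) \big\| \pi (\tau_u^{\lambda j}) F - F \big\|^2.
\end{aligned}
\end{equation}

\noindent By convexity, the right side is at least $\mu (0) \| \mathsf{m} (u) F - F \|^2$.

Write $B = B_x$. Let $F \in \ell^2 (\mathcal{V}_B)$, and set $\gamma = (\| F \|^2 - \| S_x F \|^2)^{1 / 2}$. Apply the at most $2 \Delta + 3$ factors of $S_x$ to $F$ one at a time. Each decreases the squared norm by at most $\gamma^2$. So, by \eqref{loss}, each intermediate vector is within $C \gamma$ of $F$. Using \eqref{loss} again, with $s = \lambda j_0 \in \F_p^{\times}$, we obtain
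\begin{equation*}
\| \pi (\tau_u^s) F - F \| \le C \gamma \qquad \text{for all } u \in \{ w_x \} \cup \{ e_y, f_y : y \in B \}.
\end{equation*}

The elements $\tau_{e_y}^s$ and $\tau_{f_y}^s$ generate $\Sigma_y$. The symplectic map $(a, b) \mapsto \big( a + (E - A_{\Gamma}) b, b \big)$ fixes $e_x$ and sends $f_x$ to $w_x$. So $\tau_{e_x}^s$ and $\tau_{w_x}^s$ also generate a copy of $\SL_2 (\F_p)$. As $p$ is expanding, \eqref{kazhdan} gives $\| \pi (g) F - F \| \le C \gamma$ for all $g \in \Sigma$. By Lemma \ref{generation}, the same holds for all $g \in \Sp (\mathcal{V}_B)$.

Over each local factor of $R$, every vector is a multiple of a primitive vector by a power of $\varpi$, and the symplectic group is transitive on primitive vectors. Thus the orbits of $\Sp (\mathcal{V}_B)$ are the sets $\mathcal{O}_{\mathfrak{a}} (B)$, and the average of $\pi (g)$ over this group is $P_B$. It follows that $\| (1 - P_B) F \| \le C \gamma$. By \eqref{pg}, we therefore have, for some constant $c \in (0, 1)$,
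\begin{equation*}
S_x^* S_x \le 1 - c (1 - P_B) \le 1 - c (1 - G_B) + C / p.
\end{equation*}

\noindent For large $p$, this implies the lemma with $\vartheta = 1 - c / 2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]

By greedy coloring, partition $\Gamma$ into $k = \Delta^2 + 1$ possibly empty classes $\mathcal{C}_1, \ldots , \mathcal{C}_k$, so that the sets $B_x$ are pairwise disjoint as $x$ ranges over any one class. Fix $i$, and let $\Omega$ be the union of the $B_x$ with $x \in \mathcal{C}_i$. The operators $\mathsf{m} (w_x)$ commute with one another, and operators acting on disjoint sets of sites commute. Hence
\begin{equation*}
S = \prod_{x \notin \mathcal{C}_i} \mathsf{m} (w_x) \prod_{y \notin \Omega} \mathsf{m} (e_y) \mathsf{m} (f_y) \prod_{x \in \mathcal{C}_i} S_x.
\end{equation*}

\noindent The first two products are contractions, and the third is a tensor product. So Lemma \ref{local} gives $S^* S \le Q_i$, where
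\begin{equation*}
Q_i = (1 + C / p)^n \prod_{x \in \mathcal{C}_i} \vartheta^{1 - G_{B_x}}.
\end{equation*}

The inequality $S^* S \le Q_i$ is equivalent to $S Q_i^{-1} S^* \le 1$. The $Q_i$ are positive definite and commute. By the inequality of arithmetic and geometric means, their geometric mean $Q$ satisfies $Q^{-1} \le k^{-1} \sum_i Q_i^{-1}$. Thus $S Q^{-1} S^* \le 1$, which means that
\begin{equation*}
S^* S \le Q = (1 + C / p)^n \vartheta^{\mathcal{N} / k}.
\end{equation*}

\noindent The proposition follows, with $\theta = \vartheta^{1 / (2k)}$.
\end{proof}

\subsection{Proof of Proposition \ref{overlap}}

\label{ProofOverlap}

The proof rests on the fact that an isotropic subspace of a symplectic space has at most half its dimension. Over $R$, this takes the following form.

\begin{lem}

\label{isotropic}

Let $g \in \Sp (\mathcal{V})$, and let $\mathfrak{a}_x$ be an ideal of $R$ for each $x \in \Gamma$. If $\mathcal{W} = \bigoplus_{x \in \Gamma} (\mathfrak{a}_x e_x + \mathfrak{a}_x f_x)$, then $|g \mathcal{L} \cap \mathcal{W}| \le \prod_{x \in \Gamma} |\mathfrak{a}_x|$.

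\end{lem}

\begin{proof}

Both sides are multiplicative over the local factors of $R$, so we may assume that $R = \F_p [\varpi] / (\varpi^k)$. Let $\overline{\mathcal{L}}$ be the image of $g \mathcal{L}$ in the symplectic space $\overline{\mathcal{V}} = \mathcal{V} / \varpi \mathcal{V}$; it is isotropic. For $0 \le j < k$, let $\Gamma_j = \{ x : \varpi^j \in \mathfrak{a}_x \}$.

Filter $g \mathcal{L} \cap \mathcal{W}$ by its intersections with the submodules $\varpi^j \mathcal{V}$. The $j$-th quotient embeds in $\varpi^j \mathcal{V} / \varpi^{j + 1} \mathcal{V} \cong \overline{\mathcal{V}}$. Its image lies in $\overline{\mathcal{L}}$, because $g \mathcal{L} \cap \varpi^j \mathcal{V} = \varpi^j g \mathcal{L}$. Its image is also supported on $\Gamma_j$, because $\mathfrak{a}_x \subseteq \varpi^{j + 1} R$ for $x \notin \Gamma_j$. So it is an isotropic subspace of a symplectic space of dimension $2 |\Gamma_j|$. Hence
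\begin{equation*}
\dim_{\F_p} (g \mathcal{L} \cap \mathcal{W}) \le \sum_{j = 0}^{k - 1} |\Gamma_j| = \sum_{x \in \Gamma} \dim_{\F_p} \mathfrak{a}_x. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{overlap}]

Fix a labeling $\sigma$, and let $B$ be the set of sites labeled $\star$. Each of them is a defect, so $|B| \le d(\sigma)$. Replacing $\Pi^{\star}$ by the identity at these sites gives
\begin{equation*}
\| \Pi^{\sigma} \one_{g \mathcal{L}} \|^2 \le \sum_{z \in \mathcal{V}_B} \bigg( \one_{g \mathcal{L}}, \one_{\{ z \}} \otimes \bigotimes_{x \notin B} \varphi_{\sigma_x} \bigg)^2.
\end{equation*}

\noindent Define $\mathcal{W}$ as in Lemma \ref{isotropic}, with $\mathfrak{a}_x = \sigma_x$ for $x \notin B$ and $\mathfrak{a}_x = 0$ for $x \in B$. Each tensor product on the right is supported on a coset of $\mathcal{W}$, which meets $g \mathcal{L}$ in at most $|g \mathcal{L} \cap \mathcal{W}|$ points. By Lemma \ref{isotropic} and \eqref{sizeo},
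\begin{equation*}
\| \Pi^{\sigma} \one_{g \mathcal{L}} \|^2 \le |R|^{2 |B|} \prod_{x \notin B} \frac{|\sigma_x|^2}{|o_{\sigma_x}|} \le p^{8 d(\sigma)} (1 - 4 p^{-2})^{-n} \le 2 p^{8 d(\sigma)}.
\end{equation*}

There are at most $16$ labelings without defects. Any other labeling is determined by its set of defects and its values there. Indeed, the label is constant along a shortest path from any site to the set of defects. So there are at most $(17 n)^j$ labelings with $j \ge 1$ defects. Since $p \ge C_1 n^2$, we conclude that
\begin{equation*}
\| p^{-5 \mathcal{N}} \one_{g \mathcal{L}} \|^2 = \sum_{\sigma} p^{-10 d(\sigma)} \| \Pi^{\sigma} \one_{g \mathcal{L}} \|^2 \le 32 + 2 \sum_{j \ge 1} \Big( \frac{17 n}{p^2} \Big)^j \le 36. \qedhere
\end{equation*}
\end{proof}

\end{document}
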